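\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\title{An optimal bound for the log-canonical degree of divisors on open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ and $D$ a simple
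normal crossing divisor such that $L=K_X+D$ is semiample and big. We bound the
degree $L^{n-1}\cdot Z$ of a prime divisor $Z$, with arbitrary singularities,
by a multiple of the degree of the log-canonical class of a resolution of $Z$.
The slope is an explicit function of the logarithmic Chern ratio
$\sigma=c_2L^{n-2}/L^n$. If $\sigma$ does not exceed the Chern ratio of the
quadric, the slope is $n/(n-1)+\varepsilon$, and orthogonal Shimura varieties
show that this is optimal for every $n$. On threefolds and on surfaces the
bound has finitely many exceptions. In higher dimension, outside a finite set,
the conormal varieties of the exceptions lie in a fixed subset of codimension
at least two of the projectivized cotangent bundle. The proof uses the
obstruction to lifting Frobenius modulo $p^2$ in place of an orbibundle.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

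Bogomolov \cite{Bog} showed that curves of given geometric genus on a surface
of general type with $c_1^2>c_2$ form a bounded family. Miyaoka \cite{Miy08}
bounded their canonical degree by an explicit linear function of the genus, and
Sabatino \cite{Sab} did the same on open surfaces. The qualitative side of the
subject has recently changed. As explained by Guo, Hou and Xie \cite{GHX1},
OpenAI's estimates on Witt jets \cite{OAI} imply the finiteness of rational and
elliptic curves on every surface of general type. A sharp logarithmic
inequality for curves of genus at most one is proved in \cite{GHX2}.

As far as we know, these works leave open a question discussed in \cite{McQ}
and \cite{Sab}: what is the correct coefficient of the genus? Autissier,
Chambert-Loir and Gasbarri \cite{ACG} showed by means of Shimura curves that on
surfaces the coefficient of $2g-2$ cannot be less than $2$. It is conjectured
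that $2+\varepsilon$ always works, see \cite{CR}. The inequalities of Miyaoka
and Sabatino give this value when $c_2\le\frac38c_1^2$. For the Chern ratio
$\frac12$ of the examples in \cite{ACG} they give $3$.

We study the question for divisors in varieties of any dimension, a setting
considered for smooth divisors by Lu and Miyaoka \cite{LM}. Throughout, $X$ is
a smooth complex projective variety of dimension $n\ge2$, $D$ is a simple
normal crossing divisor, possibly zero, and $L=K_X+D$ is semiample and big. We
put
\[
 \Omega=\Omega^1_X(\log D),\qquad T=\Omega^\vee,\qquad
 \sigma=\frac{c_2(\Omega)\cdot L^{n-2}}{L^n},
\]
and denote by $\PP(\Omega)$ the bundle of lines in $\Omega$. Prime divisors $Z$
are always supposed not to lie in $D$.

\begin{definition}
Let $\nu\colon Z'\to X$ be a resolution of a prime divisor $Z$ such that
$D'=\nu^{-1}(D)_{\rm red}$ has simple normal crossings. Set
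\[
 \deg Z=L^{n-1}\cdot Z,\qquad \gamma(Z)=(K_{Z'}+D')\cdot(\nu^*L)^{n-2}.
\]
By the projection formula $\gamma(Z)$ does not depend on $\nu$. For $n=2$ it is
$2g-2+\#D'$, the number denoted by $-e_{Z\setminus D}$ in \cite{Sab}.
\end{definition}

\begin{definition}
For $t>0$, we call $Z$ \emph{$t$-exceptional} if $\deg Z>0$ and
$\gamma(Z)<(1-t)\deg Z$. The \emph{conormal variety}
$\widetilde Z\subset\PP(\Omega)$ is the closure of the set of conormal lines to
$Z$ at its smooth points outside $D$. We write $\Sigma_t$ for the Zariski
closure of the union of the conormal varieties of all $t$-exceptional divisors.
\end{definition}

Since $L$ is nef and big, only finitely many prime divisors have degree zero.
Consider the polynomials
\begin{equation}\label{eq:qr}
 q_n(t)=1-(n+2)t+\binom{n+2}{2}t^2,\qquad
 r_n(t)=q_n(t)-\Bigl(t-\frac1n\Bigr)\bigl((n+1)t-1\bigr).
\end{equation}

\begin{theorem}\label{thm:main}
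Let $t>\frac1{n+1}$ and let $Y$ be an irreducible component of $\Sigma_t$ that
dominates $X$.
\begin{enumerate}
\item[(i)] If $\sigma<q_n(t)$, then $Y\neq\PP(\Omega)$.
\item[(ii)] If $\sigma<r_n(t)$, then $Y$ is not a hypersurface of $\PP(\Omega)$.
\item[(iii)] $Y$ is not generically finite over $X$.
\end{enumerate}
\end{theorem}

For $n\le3$ these three statements leave no room for $Y$. Define
\[
 a_3(\sigma)=\begin{cases}
 \dfrac{20}{15-\sqrt{40\sigma-15}}& \frac38\le\sigma\le\frac49,\\[3mm]
 \dfrac{18}{14-\sqrt{54\sigma-20}}& \frac49\le\sigma<4,
 \end{cases}
 \qquad
 a_2(\sigma)=\frac{6}{4-\sqrt{6\sigma-2}}\quad \bigl(\tfrac13\le\sigma<3\bigr).
\]
The lower bounds $\frac38$ and $\frac13$ are automatic, by the logarithmic
Miyaoka--Yau inequality.

\begin{theorem}\label{thm:bound}
Suppose that $n=3$ and $\sigma<4$, or that $n=2$ and $\sigma<3$. For every
$A>a_n(\sigma)$, all but finitely many prime divisors $Z$ satisfy
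\[
 (K_X+D)^{n-1}\cdot Z\le A\,\gamma(Z).
\]
\end{theorem}

\begin{corollary}[Optimal slope]\label{cor:optimal}
Suppose that $\sigma\le\dfrac{n^2-n+2}{2n^2}$ and let $\varepsilon>0$. If
$n\le3$, then
\begin{equation}\label{eq:optimal}
 (K_X+D)^{n-1}\cdot Z\le\Bigl(\frac n{n-1}+\varepsilon\Bigr)\gamma(Z)
\end{equation}
for all but finitely many $Z$. For arbitrary $n$ there is a closed subset of
codimension at least two in $\PP(\Omega)$ that contains the conormal varieties
of all but finitely many of the divisors violating \eqref{eq:optimal}.
\end{corollary}

Thus the slope is $\frac32+\varepsilon$ on threefolds with
$9c_2\cdot L\le4L^3$. For $n=2$ we obtain the conjectured coefficient
$2+\varepsilon$ whenever $c_1^2\ge2c_2$.

\begin{proposition}\label{prop:sharp}
Let $n\ge2$ and $t_0\in\{\frac1n,\frac1{n+1}\}$. There is an $n$-fold $X$, with
$D=0$, $K_X$ ample and $\sigma=q_n(t_0)$, carrying a family of prime divisors
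with $\gamma(Z)=(1-t_0)\deg Z$ whose conormal varieties are Zariski dense in
$\PP(\Omega)$. In particular the number $\frac n{n-1}$ in Corollary
\ref{cor:optimal} cannot be lowered in any dimension.
\end{proposition}

Here is an application which requires no genericity.

\begin{corollary}\label{cor:example}
Theorem \ref{thm:bound} applies to every smooth hypersurface of degree $d\ge8$
in $\PP^4$, and to the complement of every smooth surface of degree $d\ge7$ in
$\PP^3$. In both cases one can take $A=2.21$ when $d$ is large.
\end{corollary}

\begin{remark}
Three things are not proved here. We do not reach the conjectured coefficient on
surfaces with $c_1^2<2c_2$. For $n\ge4$ we do not exclude components of
$\Sigma_t$ of intermediate dimension. Finally, unlike \cite{Miy08,Sab}, we give
no explicit bound for the degrees of the finitely many exceptions.
\end{remark}

Let us describe the method and its sources. Modulo a prime $p$, the obstruction
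of Deligne and Illusie \cite{DI} to lifting Frobenius defines an extension $V$
of $F^*\Omega$ by $\OO_X$, with a connection. It is the inverse Cartier
transform \cite{OV} of the Higgs bundle $\Omega\oplus\OO_X$, and Langer
\cite{Lan} used this transform to prove Bogomolov--Miyaoka--Yau inequalities.
Along a divisor that lifts modulo $p^2$, the Frobenius pullback of the conormal
bundle lifts to $V$. Using such lifts to constrain subvarieties is the idea
behind Buium's $p$-jets \cite{Bui} and the Witt jets of \cite{OAI}. The accounts
of the latter in \cite{GHX1,GHX2} suggested our approach, although no result of
these three papers is used below.

On a surface section of $X$, Riemann--Roch gives a polynomial function on $V$
that vanishes on the lifted conormal lines together with its derivatives up to
an order proportional to $p$. A Wronskian and the $p$-curvature then produce an
equation for the conormal varieties whose degree is independent of $p$. The
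passage from (i) to (ii) adapts Miyaoka's use of semistability in \cite{Miy83}.
Part (iii) is Bogomolov's application of Jouanolou's theorem.

\section{Preliminaries}

\subsection{Semistability}
Let $\ell$ be large and divisible. Let $S\subset X$ be the intersection of $n-2$
general members of $|\ell L|$, so that $S=X$ if $n=2$, and let
$\Gamma\subset S$ be cut out by one more. Then $S$ and $\Gamma$ are smooth and
connected, $B=D|_S$ has simple normal crossings, and there is an exact sequence
\begin{equation}\label{eq:conormal}
 0\to\OO_S(-\ell L)^{\oplus(n-2)}\to\Omega|_S\to\Omega^1_S(\log B)\to0 .
\end{equation}
The logarithmic tangent sheaf of a reduced log canonical pair with ample
log-canonical class is semistable with respect to that class \cite{Gue}. We
apply this to the log-canonical model of $(X,D)$, which is isomorphic to $X$
near $\Gamma$. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL},
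$\Omega|_\Gamma$ is semistable. Since the characteristic is zero, so are its
symmetric powers.

Fix $m\ge1$ and put $\rho=\binom{n+m}{n}$. Semistability on a curve is an open
condition. Hence the bundles $\Sym^j\Omega|_\Gamma$, $j\le m$, remain semistable
on the fibres of a suitable arithmetic model. The next lemma holds on every such
fibre of characteristic greater than $m$.

\begin{lemma}\label{lem:slope}
Suppose $\ell>4m\rho$. Let $G_j\subset\Sym^j\Omega|_S$, $0\le j\le m$, be
saturated subsheaves such that contraction with vector fields of $S$ sends $G_j$
into $G_{j-1}$ at the generic point. Then
\[
 \sum_j c_1(G_j)\cdot\Gamma\le\frac m{n+1}(L\cdot\Gamma)\sum_j\rk G_j .
\]
\end{lemma}

\begin{proof}
Compute degrees on $\Gamma$, and put $\delta=L\cdot\Gamma$ and
$E_j=\Sym^j\Omega|_S$. Subsheaves of $E_j$ have slope at most $j\delta/n$, and
$\sum_j\rk E_j=\rho$. Suppose the inequality fails. Then $\sum_j\deg G_j>0$, so
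$\deg G_j\ge-m\rho\delta$ for every $j$.

By \eqref{eq:conormal} and the hypothesis, the contraction map
$G_j\to(E_{j-1}/G_{j-1})\otimes\Omega|_S$ takes values in a sum of copies of
$(E_{j-1}/G_{j-1})(-\ell L)$. Suppose that one of its components has image
$I\ne0$. As $I$ is a quotient of $G_j$, we have $\deg I\ge-2m\rho\delta$. As
$I(\ell L)$ is a subsheaf of $E_{j-1}/G_{j-1}$, we have
$\deg I+\ell\delta\le2m\rho\delta$. This contradicts $\ell>4m\rho$. So the
generic fibres of the $G_j$ are spaces of forms in $n$ variables, stable under
all $n$ partial derivatives.

The set of their leading monomials is therefore stable under division by a
variable. Choose a monomial $x^\alpha$ of degree $j$ uniformly at random and
divide it by $x_i$ with probability $\alpha_i/j$. The result is a uniformly
distributed monomial of degree $j-1$. Hence $\rk G_j/\rk E_j$ is nonincreasing
in $j$, and
\[
 \frac{\sum j\rk G_j}{\sum\rk G_j}\le\frac{\sum j\rk E_j}{\sum\rk E_j}
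 =\frac{mn}{n+1}.
\]
Together with $\deg G_j\le(j\delta/n)\rk G_j$, this gives the inequality after
all.
\end{proof}

\subsection{A Wronskian estimate}
In this subsection $S$ is a smooth projective surface over an algebraically
closed field of characteristic $p>\rho$, and $B$ is a simple normal crossing
divisor. Let $\Delta\ge B$ be a divisor, and let $\partial_1,\partial_2$ be
sections of $T_S(-\log B)(\Delta)$ that form a frame outside $\Delta$. Let $\cE$
be a torsion free sheaf of rank at most $\rho$, with a connection having
logarithmic poles along $B$. The operators $\nabla_i=\nabla_{\partial_i}$ satisfy
\begin{equation}\label{eq:poles}
 \nabla_i\bigl(\cE(j\Delta)\bigr)\subset\cE((j+2)\Delta).
\end{equation}
A \emph{derivative of order $j$} of a section is its image under a word of
length $j$ in $\nabla_1,\nabla_2$.

\begin{lemma}\label{lem:wronskian}
Let $0\ne s\in H^0(S,\cE(\Delta))$, and let $\cG\subset\cE$ be the saturated
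subsheaf spanned at the generic point by all derivatives of $s$. There is an
effective divisor
\[
 W\sim c_1(\cG)+c_0\Delta,\qquad c_0=\rho(2\rho+1),
\]
with the following property. Let $\rho\le N\le p$ and let $C\not\subset\Delta$
be an irreducible curve. If the derivatives of $s$ of order at most $N$ do not
generate $\cG$ at the generic point of $C$, then
$\operatorname{mult}_CW\ge N-\rho$.
\end{lemma}

\begin{proof}
The generic span of the derivatives of order at most $j$ grows strictly with $j$
until it becomes stationary. So $\cG$ has a generic basis of derivatives of order
at most $\rho$. By \eqref{eq:poles} their exterior product is a nonzero section
of $(\det\cG)(c_0\Delta)$. Let $W$ be its divisor.

Let $G$ be the stalk of $\cG$ at the generic point of $C$, and $G^{(j)}$ the
submodule generated by the derivatives of order at most $j$. The length of
$G/G^{(\rho)}$ is at most $\operatorname{mult}_CW$. We are done if
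$G^{(\rho)}\subset\dots\subset G^{(N)}$ is strictly increasing. Otherwise some
$G^{(j)}\ne G$ with $j\ge\rho$ is stable under $\nabla$. Then $G/G^{(j)}$ is a
nonzero module of finite length with a connection.

Choose a uniformizer $y$, a local vector field $\partial$ with $\partial y=1$,
and an element $u\neq0$ of this module with $yu=0$. Then
$y^i\nabla_\partial^iu=(-1)^ii!\,u$ and $y^{i+1}\nabla_\partial^iu=0$. Taking
$i=p-1$, we see that the length is at least $p\ge N-\rho$.
\end{proof}

\section{Main construction}\label{sec:construction}

In this section $k$ is an algebraically closed field of characteristic $p$, and
$(X,D)$ is the reduction of a smooth pair with relative simple normal crossings
over $W_2(k)$. We write $F$ for the absolute Frobenius.

\subsection{Definition of $V$}
Locally there are lifts $\varphi$ of Frobenius, compatible with the Frobenius of
$W_2(k)$, such that $\varphi(x)\in x^p(1+p\OO)$ for each local equation $x$ of a
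component of $D$. Following \cite{DI}, these lifts define linear maps
\[
 h_{\varphi,\varphi'}\colon F^*\Omega\to\OO_X,\quad
 F^*dg\mapsto\frac{\varphi(g)-\varphi'(g)}p,
 \qquad
 \zeta_\varphi\colon F^*\Omega\to\Omega,\quad F^*dg\mapsto\frac{d\varphi(g)}p .
\]
The condition on $\varphi(x)$ makes both maps regular on $F^*d\log x$. The maps
$h$ form a cocycle, and
$(\zeta_\varphi-\zeta_{\varphi'})(F^*\alpha)=d\,h_{\varphi,\varphi'}(F^*\alpha)$
for a local section $\alpha$ of $\Omega$.

Glue the sheaves $\OO_X\oplus F^*\Omega$, with sections $(w_\varphi,\omega)$, by
the rule $w_\varphi-w_{\varphi'}=h_{\varphi,\varphi'}(\omega)$. We obtain an
extension
\[
 0\to\OO_X\to V\to F^*\Omega\to0
\]
with a logarithmic connection
\[
 \nabla(w_\varphi,\omega)=
 \bigl(dw_\varphi-\zeta_\varphi(\omega),\nabla^{\rm can}\omega\bigr).
\]
Here $\nabla^{\rm can}$ is the canonical connection of a Frobenius pullback.

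Away from $D$, take \'etale coordinates $x_1,\dots,x_n$ and $\varphi(x_i)=x_i^p$.
Then $\zeta_\varphi(F^*dx_i)=x_i^{p-1}dx_i$. Since $(p-1)!=-1$, the linear
operator $\nabla_{\partial_i}^p$ is given by
\begin{equation}\label{eq:pcurv}
 \nabla_{\partial_i}^p(w,\omega)=
 \bigl(\langle\omega,F^*\partial_i\rangle,0\bigr).
\end{equation}
The $p$-th power of a derivation is a derivation, so \eqref{eq:pcurv} has the
following two consequences.
\begin{enumerate}
\item[(a)] $\Sym^mV$ has an increasing horizontal filtration with quotients
$F^*\Sym^j\Omega$, $0\le j\le m$. The operator $\nabla_{\partial_i}^p$ lowers
$j$ by one and induces contraction with $F^*\partial_i$.
\item[(b)] Sections of $\Sym^mV^\vee$ are polynomials in $(w,\omega)$. The
degree in $w$ defines an increasing horizontal filtration with quotients
$F^*\Sym^{m-j}T$, and $\nabla_{\partial_i}^p$ acts as
$-(F^*\partial_i)\,\partial/\partial w$.
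\end{enumerate}
All these quotients carry the canonical connection. By Cartier descent, a
saturated horizontal subsheaf of $F^*E$, with $E$ torsion free on a smooth
variety, is of the form $F^*G$ for a saturated subsheaf $G\subset E$.

\subsection{Lifting the conormal bundle}

\begin{lemma}\label{lem:lift}
Let $\nu\colon(Z',D')\to(X,D)$ be a morphism of simple normal crossing pairs that
lifts, as a morphism of such pairs, to $W_2(k)$. Let $\cN\to\nu^*\Omega$ be a map
from a line bundle whose composite with
$d\nu\colon\nu^*\Omega\to\Omega^1_{Z'}(\log D')$ is zero. Then
$F^*\cN\to\nu^*F^*\Omega$ lifts to a map $F^*\cN\to\nu^*V$.
\end{lemma}

\begin{proof}
Choose local lifts of Frobenius $\varphi$ on $X$ and $\psi$ on $Z'$, as above.
The formula
\[
 \eta_{\varphi,\psi}(F^*dg)=\frac{\nu^*\varphi(g)-\psi(\nu^*g)}p
\]
defines a linear map $\nu^*F^*\Omega\to\OO_{Z'}$. It is regular on logarithmic
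forms, because an equation of a component of $D$ pulls back to a unit times a
monomial in the equations of $D'$.

Replacing $\psi$ by $\psi'$ changes $\eta_{\varphi,\psi}$ by
$h_{\psi,\psi'}\circ F^*d\nu$, which vanishes on $F^*\cN$. Moreover
$\eta_{\varphi,\psi}-\eta_{\varphi',\psi}=\nu^*h_{\varphi,\varphi'}$. Hence the
local maps $u\mapsto(\eta_{\varphi,\psi}(u),u)$ glue.
\end{proof}

The lift is constructed on $Z'$, and nothing is required at the points where
different branches of $\nu(Z')$ meet. This is why the singularities of $Z$ do
not enter our estimates.

\section{Proof of Theorem \ref{thm:main}}

We prove (i) and (ii) together, by contradiction. Suppose either that
$Y=\PP(\Omega)$ and $\sigma<q_n(t)$, or that $Y$ is a hypersurface and
$\sigma<r_n(t)$. Fix a rational number $\tau$ with $\frac1{n+1}<\tau<t$ for which
the same strict inequality holds. Fix also countably many distinct
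$t$-exceptional divisors $Z_i$ whose conormal varieties lie in $Y$ and have
dense union.

\subsection{A Chern class computation}
In the first case set $Q=0$. In the second let $Q\in H^0(X,\Sym^eT\otimes P)$ be
an equation of $Y$, where $e\ge1$ and $P$ is a line bundle. Since $\Sym^eT$ is
semistable on a general curve $\Gamma$,
\begin{equation}\label{eq:P}
 P\cdot L^{n-1}\ge\frac en\,L^n .
\end{equation}
Let $\cA_j$ be the quotient of $\Sym^jT$ by the multiples of $Q$. For $m$ with
$m\tau\in\mathbb Z$ put
\[
 \Lambda=\OO_X(m\tau L),\qquad M=\bigoplus_{j=0}^m\cA_j\otimes\Lambda .
\]

\begin{lemma}\label{lem:ch}
If $m$ is large, then $\ch_2(M)\cdot L^{n-2}>0$.
\end{lemma}

\begin{proof}
Let $E$ be the bundle $T\oplus\OO_X$ formally twisted by $\tau L$, and put
$s_2=c_1(E)^2-c_2(E)$. Then
\[
 c_1(E)=\bigl((n+1)\tau-1\bigr)L,\qquad
 s_2\cdot L^{n-2}=\bigl(q_n(\tau)-\sigma\bigr)L^n .
\]
By the splitting principle, $c_1(\Sym^mE)$ and $\ch_2(\Sym^mE)$ are polynomials
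in $m$, with top terms $c_1(E)\,m^{n+1}/(n+1)!$ and $s_2\,m^{n+2}/(n+2)!$. In the
first case $M=\Sym^mE$, and we are done.

In the second case $M$ is the quotient of $\Sym^mE$ by the twist of
$\Sym^{m-e}E$ by $e\tau L-P$. Hence
\[
 \ch_2(M)=\frac{m^{n+1}}{(n+1)!}
 \bigl(e\,s_2+(P-e\tau L)\,c_1(E)\bigr)+O(m^n).
\]
By \eqref{eq:P} and $(n+1)\tau>1$, the product of the bracket with $L^{n-2}$ is
at least $e\,(r_n(\tau)-\sigma)L^n>0$.
\end{proof}

\subsection{Restriction to a surface}
Fix such an $m$. Then fix $\ell>4m\rho$, large and divisible, and choose $S$ and
$\Gamma$ very general. By Bertini's theorem $Y|_S$ is integral. So in the second
case $Q|_S$ vanishes at only finitely many points of $S$, and in both cases the
sheaves $\cA_j|_S$ are torsion free. From now on $\cA_j$, $\Lambda$ and $M$
denote the restrictions to $S$.

Let $\nu_i\colon Z_i'\to X$ be the chosen resolution of $Z_i$, and let $\cN_i$ be
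the kernel of $\nu_i^*\Omega\to\Omega^1_{Z_i'}(\log D_i')$. It is reflexive of
rank one, hence a line bundle. The map is generically onto, so
\[
 \cN_i\cdot(\nu_i^*L)^{n-2}\ge\deg Z_i-\gamma(Z_i)>t\deg Z_i .
\]
The curves $C_i'=\nu_i^{-1}(S)$ are smooth and irreducible. They map birationally
onto distinct curves $C_i\subset S$, and
\begin{equation}\label{eq:N}
 \deg\cN_i|_{C_i'}>t\,L\cdot C_i .
\end{equation}

The conormal lifts $\widetilde Z_i|_S$ of these curves are dense in $Y|_S$.
Indeed, consider the variety of tuples $(y,H_1,\dots,H_{n-2})$, where $y\in Y$ and
the $H_j\in|\ell L|$ pass through the image of $y$. It is a product of projective
bundles over $Y$, so the preimages of the $\widetilde Z_i$ are dense in it. They
remain dense in its geometric generic fibre over $|\ell L|^{n-2}$. All the data
are defined over a countable field, so the same is true for a very general fibre.

Choose rational functions $x_1,\dots,x_n$ on $X$ that are \'etale coordinates at
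a general point of $S$, with $S$ given there by $x_3=\dots=x_n=0$. In the second
case $Q$ is irreducible over $\mathbb C(S)$. After exchanging $x_1$ and $x_2$ if
necessary, we may then suppose that
\begin{equation}\label{eq:coprime}
 \partial_1\text{ does not divide }Q\text{ at the generic point of }S.
\end{equation}
Choose a divisor $\Delta\ge B$ on $S$ adapted to $\partial_1,\partial_2$ as in
\S2.2, and such that $|\Delta-K_S|\ne\emptyset$. Let $H$ be very ample on $S$.

Since $L|_S$ is big, we may discard finitely many indices and find
$0<\epsilon\le1$ such that $C_i\not\subset\Delta$ and
$m(t-\tau)L\cdot C_i\ge\epsilon\,\Delta\cdot C_i$ for all $i$. By \eqref{eq:N},
the line bundle $J_i=(\cN_i^{-m}\otimes\nu_i^*\Lambda)|_{C_i'}$ then satisfies
\begin{equation}\label{eq:J}
 \deg J_i<-\epsilon\,\Delta\cdot C_i .
\end{equation}
As $Q$ vanishes on $\widetilde Z_i$, evaluation on conormal vectors gives maps
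\[
 \mathrm{ev}_i\colon\nu_i^*(\cA_m\otimes\Lambda)\to J_i .
\]

\subsection{Choice of constants and of a prime}
Spread out $X,D,S,\Gamma,Q,H,\Delta$ and the coordinates over a finitely
generated subring $R_0\subset\mathbb C$. After localizing $R_0$, the properties
of these data listed above hold on all geometric fibres, and so does Lemma
\ref{lem:slope}. The divisors $Z_i$ are not part of these data. We now fix three
constants.

First, each $\cA_j\otimes\Lambda$ embeds in a sum of copies of a power of
$\OO_S(H)$. Localizing again, we find $b\ge0$ such that $c_1(G)\cdot H\le b$ for
every subsheaf $G\subset\cA_j\otimes\Lambda$, $j\le m$, on every geometric fibre.

Second, we use Grothendieck's lemma \cite[Lemme 2.5]{Gro}: on the fibres of a
projective family over a noetherian base, the torsion free quotients of a given
coherent sheaf whose degrees are bounded above form a bounded family. So there is
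an integer $h$ such that, on every geometric fibre, each nonzero saturated
subsheaf $G\subset\cA_m\otimes\Lambda$ satisfies
\begin{equation}\label{eq:h}
 c_1(G)\cdot H\ge-mb-c_0\,\Delta\cdot H
 \quad\Longrightarrow\quad H^0(S,G(hH))\ne0 .
\end{equation}

Third, fix an integer $\mu>2(m+1)b/\epsilon$.

Over $\mathbb C$, the space $H^0(S,\cA_m\otimes\Lambda(hH))$ has finite
dimension. By density, no nonzero element of it is killed by all but finitely many
of the $\mathrm{ev}_i$. We can therefore choose disjoint finite sets of indices
$I_1,\dots,I_\mu$ such that the maps
\begin{equation}\label{eq:inj}
 H^0\bigl(S,\cA_m\otimes\Lambda(hH)\bigr)\longrightarrow
 \bigoplus_{i\in I_a}H^0\bigl(C_i',J_i(hH)\bigr),\qquad a=1,\dots,\mu,
\end{equation}
are injective. From now on we keep only the indices in $I_1\cup\dots\cup I_\mu$.

Enlarge $R_0$ to a finitely generated ring $R$ over which the corresponding
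$Z_i',D_i',\nu_i,\cN_i$ are defined. After localizing, $R$ is smooth over
$\mathbb Z$, the pairs $(Z_i',D_i')$ have relative simple normal crossings, and
on all geometric fibres the following hold: the $C_i$ are distinct integral
curves not in $\Delta$, the $C_i'$ are their normalizations, and the maps
\eqref{eq:inj} are injective.

The ring $R$ has closed points of arbitrarily large residue characteristic $p$.
By smoothness, each gives a homomorphism $R\to W_2(k)$ with
$k=\overline{\mathbb F}_p$. We pass to the fibre over $k$, without changing
notation, so that Section \ref{sec:construction} applies. None of
$m,\rho,\epsilon,b,h,\mu$ depends on $p$.

\subsection{Existence of a section}
The equation $F^*Q$ is a horizontal section of $\Sym^eV^\vee\otimes F^*P$. Let
$\cM$ be the quotient of $\Sym^mV^\vee|_S\otimes F^*\Lambda$ by its multiples. It
has a logarithmic connection and, by (b), a horizontal filtration
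\[
 \cM_0\subset\dots\subset\cM_m=\cM,\qquad
 \cM_j/\cM_{j-1}=F^*(\cA_{m-j}\otimes\Lambda).
\]
In particular it is torsion free, of rank at most $\rho$.

\begin{proposition}\label{prop:section}
If $p$ is large, then $H^0(S,\cM)\ne0$.
\end{proposition}

\begin{proof}
Riemann--Roch gives $\chi(\cM)=p^2\ch_2(M)+O(p)$, which is positive for large
$p$ by Lemma \ref{lem:ch}. It remains to prove that $H^2(S,\cM)=0$.

Suppose not. By Serre duality there is a nonzero map $\cM\to\OO_S(K_S)$. Since
$p>m$ and $|\Delta-K_S|\neq\emptyset$, it gives a nonzero section of
$\cE(\Delta)$, where $\cE=\Sym^mV|_S\otimes F^*\Lambda^{-1}$. Lemma
\ref{lem:wronskian} provides a nonzero horizontal subsheaf $\cG\subset\cE$ with
$c_1(\cG)\cdot\Gamma\ge-c_0\,\Delta\cdot\Gamma$, because $\Gamma$ is nef.

Give $\cG$ the filtration induced by (a). By Cartier descent, the saturations of
its graded pieces are of the form $F^*(G_j\otimes\Lambda^{-1})$, with
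$G_j\subset\Sym^j\Omega|_S$ saturated. As $\cG$ is stable under $\nabla_1^p$ and
$\nabla_2^p$, the $G_j$ satisfy the hypothesis of Lemma \ref{lem:slope}.
Therefore
\[
 -c_0\,\Delta\cdot\Gamma\le c_1(\cG)\cdot\Gamma
 \le-pm\Bigl(\tau-\frac1{n+1}\Bigr)(L\cdot\Gamma)\rk\cG ,
\]
which is impossible for large $p$.
\end{proof}

\subsection{An equation of bounded degree}

\begin{proof}[Proof of Theorem \ref{thm:main}, (i) and (ii)]
Take $0\ne s\in H^0(S,\cM)$, and let $\cG\subset\cM$ and $W$ be given by Lemma
\ref{lem:wronskian}. The saturations of the graded pieces of $\cG$ are of the
form $F^*G_j$, with $G_j\subset\cA_{m-j}\otimes\Lambda$ saturated. In particular
$\cG\cap\cM_0=F^*G_0$. We have
\[
 0\le W\cdot H\le p\sum_{j=0}^m c_1(G_j)\cdot H+c_0\,\Delta\cdot H .
\]
By the choice of $b$, it follows that
\begin{equation}\label{eq:two}
 W\cdot H\le p(m+1)b+c_0\,\Delta\cdot H,\qquad
 c_1(G_0)\cdot H\ge-mb-c_0\,\Delta\cdot H .
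\end{equation}

We claim that $G_0\ne0$. Let $u\neq0$ be an element of the generic fibre of
$\cG$, of degree $j$ in $w$ and with leading coefficient $u_j$. By (b),
\[
 (\nabla_1^p)^ju=(-1)^jj!\,(F^*\partial_1)^ju_j ,
\]
and this lies in the generic fibre of $\cG\cap\cM_0$. It is nonzero, because
$j\le m<p$ and, by \eqref{eq:coprime}, $F^*\partial_1$ is not a zero divisor
modulo $F^*Q$. This proves the claim. By \eqref{eq:two} and \eqref{eq:h} there is
a section
\[
 0\ne v\in H^0(S,G_0(hH))\subset H^0\bigl(S,\cA_m\otimes\Lambda(hH)\bigr).
\]

Now we use the divisors. By Lemma \ref{lem:lift}, polynomials on $V$ can be
evaluated on $F^*\cN_i$. This evaluation kills $F^*Q$, so on $C_i'$ it defines a
map
\[
 \pi_i\colon\nu_i^*\cM\to F^*J_i
\]
whose restriction to $\nu_i^*\cM_0$ is $F^*\mathrm{ev}_i$. Put
$N=\lfloor\epsilon p/2\rfloor$. By \eqref{eq:poles}, a derivative of $s$ of order
$j\le N$ is a section of $\cM(2j\Delta)$. Its image under $\pi_i$ is a section of
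a line bundle of degree $p\deg J_i+2j\,\Delta\cdot C_i$. This degree is negative
by \eqref{eq:J}, so the image is zero.

Call an index $i$ \emph{good} if the derivatives of order at most $N$ generate
$\cG$ at the generic point of $C_i$. For a good index, $\pi_i$ vanishes on $\cG$.
Hence $\mathrm{ev}_i$ vanishes on $G_0$, and $\mathrm{ev}_i(v)=0$.

By Lemma \ref{lem:wronskian} and \eqref{eq:two}, the number of indices that are
not good is at most
\[
 \frac{p(m+1)b+c_0\,\Delta\cdot H}{\lfloor\epsilon p/2\rfloor-\rho},
\]
which is less than $\mu$ for large $p$. So one of the sets $I_a$ consists of good
indices. Then $v$ lies in the kernel of the corresponding map \eqref{eq:inj}, a
contradiction.
\end{proof}

\subsection{The generically finite case}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
We work over $\mathbb C$ again. Suppose that $Y$ is generically finite over $X$.
Let $\widehat Y$ be a resolution of $Y$ and $\pi\colon\widehat Y\to X$ the induced
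map. Infinitely many $t$-exceptional divisors $Z$ have $\widetilde Z\subset Y$.
For all but finitely many of them, the strict transform
$\widehat Z\subset\widehat Y$ of $\widetilde Z$ is a prime divisor birational to
$Z$.

The tautological line in $\pi^*\Omega$ defines a nonzero rational $1$-form
$\alpha$ on $\widehat Y$, up to a rational factor. The $\widehat Z$ are solutions
of the Pfaff equation $\alpha=0$, again with finitely many exceptions. By
Jouanolou's theorem \cite{Jou}, a Pfaff equation on a projective manifold with
infinitely many solution hypersurfaces has a rational first integral.

After further blowing up and Stein factorization, we may thus suppose that
$\widehat D=\pi^{-1}(D)_{\rm red}$ has simple normal crossings, and that
infinitely many $\widehat Z$ are fibres of a morphism from $\widehat Y$ to a
curve. The logarithmic ramification formula gives
$K_{\widehat Y}+\widehat D=\pi^*L+R_\pi$ with $R_\pi$ effective. Choose one of our
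fibres $\widehat Z$ that is smooth, transverse to $\widehat D$ and not contained
in $R_\pi$. Its normal bundle is trivial, so by adjunction
\[
 \gamma(Z)=(\pi^*L+R_\pi)\cdot(\pi^*L)^{n-2}\cdot\widehat Z\ge\deg Z .
\]
This contradicts the fact that $Z$ is $t$-exceptional.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}, of the corollaries and of
Proposition \ref{prop:sharp}}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Put $t=1-1/A$. From \eqref{eq:qr},
\[
 q_2(t)=6t^2-4t+1,\qquad q_3(t)=10t^2-5t+1,\qquad
 r_3(t)=6t^2-\tfrac83t+\tfrac23 .
\]
For $n=2$, the condition $A>a_2(\sigma)$ says that $t>(2+\sqrt{6\sigma-2})/6$.
This means $t>\frac13$ and $\sigma<q_2(t)$.

For $n=3$, both $q_3$ and $r_3$ increase for $t\ge\frac14$. The smaller of the
two is $q_3$ on $[\frac14,\frac13]$ and $r_3$ afterwards, and both equal
$\frac49$ at $t=\frac13$. The larger roots of $q_3=\sigma$ and $r_3=\sigma$ are
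$(5+\sqrt{40\sigma-15})/20$ and $(4+\sqrt{54\sigma-20})/18$. So $A>a_3(\sigma)$
means $t>\frac14$ and $\sigma<\min\{q_3(t),r_3(t)\}$.

The fibres of $\PP(\Omega)\to X$ have dimension $n-1\le2$. By Theorem
\ref{thm:main}, no component of $\Sigma_t$ dominates $X$. The $t$-exceptional
divisors therefore lie in a proper closed subset of $X$, and are finite in
number. Every other divisor of positive degree satisfies
$\deg Z\le A\gamma(Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:optimal}]
We have
\[
 q_n(\tfrac1n)=r_n(\tfrac1n)=\frac{n^2-n+2}{2n^2},\qquad
 q_n'(\tfrac1n)=\frac{n+2}n,\qquad r_n'(\tfrac1n)=\frac{n+1}n,
\]
and both polynomials are convex. Hence $\sigma<\min\{q_n(t),r_n(t)\}$ for every
$t>\frac1n$. Apply Theorem \ref{thm:main} with
$1/(1-t)=\frac n{n-1}+\varepsilon$. The components of $\Sigma_t$ that do not
dominate $X$ contain only finitely many conormal varieties. The others have
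codimension at least two, and do not exist if $n\le3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
The examples are Shimura varieties, as in \cite{ACG}. Let $t_0=\frac1n$. Take a
quadratic space over a real quadratic field, of signature $(n,2)$ at one place
and definite at the other. Let $U$ be its completion at the first place, and
$\mathcal D$ a connected component of the space of negative isotropic lines in
$U\otimes\mathbb C$. Let $X$ be the quotient of $\mathcal D$ by a neat arithmetic
group. It is smooth and projective, and $K_X\equiv n\lambda$ is ample, where
$\lambda$ is the tautological line bundle.

By Hirzebruch proportionality, $\sigma$ equals the Chern ratio of the quadric.
The total Chern class of the quadric is $(1+x)^{n+2}/(1+2x)$, where $x$ is the
hyperplane class. Hence $\sigma=(n^2-n+2)/(2n^2)=q_n(\frac1n)$.

For a positive vector $u\in U$, the hypersurface
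$\mathcal D_u=\mathcal D\cap u^\perp$ is a domain of the same type, of dimension
$n-1$. If $u$ is rational, its image in $X$ is a prime divisor $Z_u$. The
normalization of $Z_u$ is a smooth compact quotient of $\mathcal D_u$, with
canonical class $(n-1)\lambda$. Thus $\gamma(Z_u)=(1-\frac1n)\deg Z_u$.

Rational vectors are dense in $U$. So the closure of $\bigcup\widetilde Z_u$
contains the conormal lines of $\mathcal D_u$ for all real positive $u$. At a
point of $\mathcal D$, the projectivized cotangent space is
$\PP(U^+\otimes\mathbb C)$, where $U^+$ is the positive real $n$-plane orthogonal
to that point. The conormal lines just found fill the real projective space
$\PP(U^+)$, which is Zariski dense in it.

For $t_0=\frac1{n+1}$, use instead a hermitian space over a quartic CM field, of
signature $(n,1)$ at one place and definite at the other. Now $X$ is a compact
ball quotient, with $K_X\equiv(n+1)\lambda$ and
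$\sigma=\frac n{2(n+1)}=q_n(\frac1{n+1})$. The normalization of $Z_u$ has
canonical class $n\lambda$. The hypersurfaces $\mathcal D_u$ realize every
conormal direction at every point, and density follows as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
In the two cases $L$ is ample, and $\sigma$ equals respectively
\[
 \frac{d^2-5d+10}{(d-5)^2}\qquad\text{and}\qquad\frac{d^2-4d+6}{(d-4)^2}.
\]
These numbers are less than $4$ in the stated ranges and tend to $1$. Finally,
$a_3(1)=18/(14-\sqrt{34})<2.21$.
\end{proof}

\end{document}
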